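\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\mc}{\textsc{Vertex Multicut}}
\newcommand{\ec}{\textsc{Edge Multicut}}
\newcommand{\mcc}{\textsc{Multicut Compression}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title{Single-exponential algorithms for multicut\\ parameterized by the size of the cutset}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \mc, the input is an undirected graph, a list of pairs of vertices, and an integer $p$, and all the pairs have to be separated by deleting at most $p$ vertices. In \ec, edges are deleted instead. Marx and Razgon solved both problems in time $2^{O(p^3)}\cdot n^{O(1)}$, and Chu et al.\ recently improved this to $p^{O(p)}\cdot n^{O(1)}$. We give a deterministic algorithm for both problems with running time $2^{O(p)}\cdot n^{O(1)}$. A randomized version of the algorithm is single-exponential and near-linear at the same time: on inputs of size $\ell$, it runs in time $2^{O(p)}\cdot \ell\log^{O(1)}\ell$.
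\end{abstract}

\section{Introduction}

A single pair of vertices can be separated optimally by network flow, but the task becomes hard as soon as a few pairs have to be separated at once. The input of \ec\ is an undirected graph $G$, terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$, and an integer $p$. We have to delete at most $p$ edges so that no $s_i$ stays connected to its $t_i$. This is NP-hard already for $k=3$ \cite{DJPSY}. In the more general \mc\ problem, we delete at most $p$ vertices instead. Throughout, $n=|V(G)|$, and $\ell=|V(G)|+|E(G)|+k$ is the size of the input.

Marx and Razgon \cite{MR14} solved both problems in time $2^{O(p^3)}\cdot n^{O(1)}$. The best published bound is $p^{O(p)}\cdot n^{O(1)}$, due to Chu et al.~\cite{Chu}. We make the dependence on $p$ single-exponential.

\begin{theorem}\label{th:main}
\mc\ and \ec\ can be solved deterministically in time $2^{O(p)}\cdot n^{O(1)}$.
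\end{theorem}

In particular, an optimum multicut can be found in polynomial time if its size is $O(\log n)$. With randomization, the dependence on the size of the input can be made near-linear as well.

\begin{theorem}\label{th:fast}
There is a randomized algorithm for \mc\ and \ec\ with running time $2^{O(p)}\cdot \ell\log^{O(1)}\ell$. It outputs only valid solutions, and if a solution exists, then it finds one with probability at least $2/3$.
\end{theorem}

\textbf{Previous work.}
Fixed-parameter tractability in $p$ was proved independently in \cite{MR14} and by Bousquet, Daligault, and Thomass\'e \cite{BDT}. The algorithm of \cite{MR14} compresses a known multicut $W$. It has two expensive steps: it removes the \emph{shadow} of the solution (the part of the graph cut off from $W$) by sampling important separators, and it branches until every component of $G\setminus W$ has at most two neighbors in $W$. What remains is an instance of \textsc{Almost 2SAT}. The better shadow removal of Chitnis et al.~\cite{CCHM} leads to the bound $p^{O(p^2)}\cdot n^{O(1)}$, as explained in \cite{Chu}. Chu et al.\ redesign both steps and pay $p^{O(p)}$ for each. They also pay this much for guessing how the solution partitions $W$. Single-exponential time was known for finding a 2-approximation \cite{LMRSZ}. Concerning the size of the input, Anand, Lee, Long, and Saranurak \cite{ALLS} recently solved \ec\ in randomized time $f(p)\cdot\ell^{1+o(1)}$. Theorem~\ref{th:fast} uses their algorithm for listing important separators as a black box; Theorem~\ref{th:main} does not.

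\textbf{Our techniques.}
We keep iterative compression \cite{RSV} and the choice of a solution $S$ that is closest to $W$ \cite{MR14}. Let us label the components of $G\setminus S$ that meet $W$. First we compute, for every vertex, a list of two labels that contains all the labels occurring next to it (Section~\ref{sec:labels}). This is our counterpart of the bipedal reductions of \cite{MR14,BDT,KMPSW,Chu}, and like some of them it relies on isolating cuts. We introduce the labels one at a time, so that every guess has a constant number of answers. The partition of $W$ is found along the way.

Given the lists, there is a 2CNF formula that describes $S$ whatever its shadow is, but charges each deleted vertex twice. It is related to the formula behind the 2-approximation of \cite{MR09}. A vertex that is known to be outside the shadow can be \emph{tied}: it then gets essentially the encoding of \cite{MR14} and is charged only once. Thus we want to tie all of $S$ and nothing in the shadow. Earlier algorithms find such a set in one step, without looking at the terminal pairs. We grow it in rounds and let the formula guide us (Section~\ref{sec:flow}). Branching on the implication network, in the manner of \cite{IOY,RS}, yields either a solution or a large flow. The flow gives a system of paths in $G$ through at least half of the untied vertices of $S$.

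The main new step uses these paths to tie a constant fraction of the $t$ untied vertices of $S$ at a cost of $O(t\log(4p/t))$ bits (Section~\ref{sec:locate}). These costs add up to $O(p)$. The obstacle to sampling important separators this cheaply is that a vertex of $S$ can be adjacent to many components of the shadow, and we cannot pay for it each time. We therefore sample large sets first and discard their neighborhoods. Discarding damages the graph, so we find only a \emph{container} for each component. Charging a container for every path it meets prevents it from swallowing too much of the solution. A second pass then recovers the components exactly.

\textbf{What remains open.}
The natural goal is a deterministic algorithm with running time $2^{O(p)}\cdot\ell$, and we do not reach it: Theorem~\ref{th:main} has a larger polynomial factor, and Theorem~\ref{th:fast} needs randomness and logarithmic factors. The constants in our exponents are very large. Since the paths come from the terminal pairs, we also do not obtain a general-purpose shadow removal theorem.

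\section{Framework: compression, shadows, guesses}\label{sec:framework}

Let $\T$ be the set of terminal pairs and let $V=V(G)$. A set $S\subseteq V$ \emph{separates} a pair if no component of $G\setminus S$ contains both of its vertices; terminals may be deleted. A \emph{multicut} separates every pair. We write $N(K)$ and $N[K]$ for the open and closed neighborhood of a set $K$. Paths may consist of one vertex, disjoint paths are vertex-disjoint, logarithms are binary, and $p\ge1$.

It is enough to treat \mc. Given an instance of \ec, subdivide every edge, replace each original vertex $v$ by twins $v^1,\dots,v^{p+1}$, and replace each pair $(u,v)$ by the pairs $(u^i,v^i)$. The size becomes $O(p\ell)$, and an edge multicut gives a vertex multicut of the same size. Conversely, a vertex multicut of size at most $p$ contains no twin with index $i$ for some $i$, so its subdivision vertices give an edge multicut.

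\subsection{Compression}

\begin{center}
\fbox{\parbox{0.9\linewidth}{\mcc\smallskip

\begin{tabular}{rl}
\emph{Input:} & An instance $(G,\T,p)$ and a multicut $W$ with $|W|\le p+1$.\\
\emph{Output:} & A multicut of size at most $p$, or ``NO'' if there is none.
\end{tabular}}}
\end{center}

\begin{lemma}\label{lem:compression}
\mcc\ can be solved deterministically in time $2^{O(p)}\cdot\ell^{O(1)}$. It can also be solved in randomized time $2^{O(p)}\cdot\ell\log^{O(1)}\ell$, where the only possible error is a false ``NO'' and has probability at most $\ell^{-2}$.
\end{lemma}

\begin{proof}[Proof (of Theorems~\ref{th:main} and~\ref{th:fast})]
Start with $W=\emptyset$. While some pair $(u,v)$ is not separated by $W$, let $\T'$ consist of $(u,v)$ and the pairs that $W$ separates. Compress the multicut $W\cup\{u\}$ of $\T'$ and let the result be the new $W$; if there is no result, answer ``NO''. The set of separated pairs grows in every iteration, so there are at most $k$ iterations. This proves Theorem~\ref{th:main}.

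For Theorem~\ref{th:fast}, choose $(u,v)$ uniformly among the unseparated pairs; the analysis follows an idea of Clarkson \cite{Clarkson}. Suppose that $r$ pairs are unseparated at some moment. Call a set $X$ with $|X|\le p$ \emph{alive} if it separates all the pairs that the current $W$ separates. If $X$ is alive and leaves more than $r/2$ pairs unseparated, then the next iteration picks one of these with probability more than $1/2$, and $X$ is never alive again. There are at most $(n+1)^p$ sets $X$, and $W$ itself is always alive. Hence, with probability at least $1-\ell^{-2}$, at most $r/2$ pairs are unseparated after $O(p\log\ell)$ further iterations. So we may stop after $O(p\log^2\ell)$ iterations, and the total error probability is $O(1/\ell)$. Instances of bounded size are solved by brute force.
\end{proof}

\subsection{Shadows}

From now on, we fix an instance of \mcc\ that has a solution. For a multicut $S$, let $R$ be the set of vertices reachable from $W\setminus S$ in $G\setminus S$, and let $D=V\setminus(R\cup S)$ be the \emph{shadow}. There is no edge between $R$ and $D$. We fix a minimum multicut $S$ for which $|R|$ is as small as possible. The following is the pushing argument of \cite{MR14}.

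\begin{lemma}\label{lem:closest}
If $K\subseteq V\setminus W$ meets $S$, then $|N(K)\cap R|>|K\cap S|$.
\end{lemma}
\begin{proof}
Suppose not. Let $S'=(S\setminus K)\cup(N(K)\cap R)$ and $R'=R\setminus N[K]$. Then $|S'|\le|S|$, $W\subseteq R'\cup S'$, and $N(R')\subseteq S'$. A path joining a terminal pair meets $W$. If it avoided $S'$, it would lie in $R'\subseteq R$, which is impossible. Thus $S'$ is a multicut, so $|S'|=|S|$ and $N(K)\cap R\neq\emptyset$. Only vertices of $R'\subsetneq R$ are reachable from $W\setminus S'$ in $G\setminus S'$, contradicting the choice of $S$.
\end{proof}

\subsection{Guesses and important sets}

We describe the algorithm as a \emph{guessing procedure}, which has two extra operations.
\begin{itemize}
\item It can \emph{guess} a bit, at cost $1$.
\item It can make a \emph{separation step}. The procedure supplies a universe and integers $a,b\ge1$, and the analysis names disjoint subsets $A,B$ with $|A|\le a$ and $|B|\le b$. The step returns some set that contains $A$ and avoids $B$, at cost $a\log(2+b/a)$.
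\end{itemize}
A run is \emph{correct} if every guess has the value prescribed by the analysis and every separation step behaves as specified. Our statements about guessing procedures, including the bounds on cost and time, refer to all correct runs. The next two lemmas follow from known results; see Appendix~\ref{app}.

\begin{lemma}\label{lem:separation}
A separation step of cost $\kappa$ on a universe of size $u\ge4$ can be simulated in time $2^{O(a)}(u+b)^{O(1)}$ by guessing $O(\kappa+\log\log u)$ bits. Alternatively, including each element independently with probability $a/(a+b)$ succeeds with probability $2^{-O(\kappa)}$.
\end{lemma}

Let $G'$ be a graph and $U\subseteq V(G')$. A connected set $K\subseteq U$ is \emph{important} in $(G',U)$ if there is no connected set $K'$ with $K\subsetneq K'\subseteq U$ and $|N_{G'}(K')|\le|N_{G'}(K)|$. The \emph{order} of $K$ is $|N_{G'}(K)|$. Every connected subset of $U$ is contained in an important set of no larger order.

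\begin{lemma}\label{lem:important}
Every vertex is in at most $4^d$ important sets of order at most $d$. If $G'$ has size $O(\ell)$, then all these sets can be listed in time $2^{O(d)}\cdot\ell^{O(1)}$, or in randomized time $2^{O(d)}\cdot\ell\log^{O(1)}\ell$ with success probability at least $1/2$.
\end{lemma}

\subsection{Labels, paths, and flows}

The algorithm rests on three lemmas. The first is proved in Section~\ref{sec:labels}.

\begin{lemma}[two labels]\label{lem:labels}
There is a guessing procedure of cost $O(p)$, without separation steps, that finds the following for some numbering $R_1,R_2,\dots$ of the components of $G[R]$:
\begin{enumerate}
\item a set $S_0$ with $W\cap S\subseteq S_0\subseteq S$;
\item for every $w\in W\setminus S$, the index $c$ with $w\in R_c$;
\item for every $v\in V\setminus S_0$, a list $\Lambda(v)$ of at most two indices that contains every $c$ with $v\in N[R_c]$.
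\end{enumerate}
\end{lemma}

The second, proved in Section~\ref{sec:locate}, is our substitute for shadow removal.

\begin{lemma}[locating]\label{lem:locate}
There is a constant $\delta>0$ with the following property. Suppose that we are given a set $F$ with $W\subseteq F\subseteq R\cup S$, the number $t=|S\setminus F|\ge1$, and a collection $\cP$ of paths in $G\setminus F$ (repetitions allowed) such that
\begin{enumerate}
\item[(P1)] every vertex is on at most $4$ of the paths,
\item[(P2)] at most $24t$ of the paths meet $S\cup D$, and
\item[(P3)] at least $t$ of the paths contain exactly one or two vertices of $S$.
\end{enumerate}
Then a guessing procedure of cost $O(t\log(4p/t))$ with $O(\log(2t))$ separation steps finds a set $F'\subseteq R\cup S$ that contains at least $\delta t$ vertices of $S\setminus F$.
\end{lemma}

The third is derived from Lemma~\ref{lem:locate} in Section~\ref{sec:flow}.

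\begin{lemma}[solving]\label{lem:solve}
Given the output of Lemma~\ref{lem:labels}, a guessing procedure of cost $O(p)$ with $O(\log^2(2p))$ separation steps finds a multicut of size at most $p$.
\end{lemma}

It will be apparent from the proofs that these procedures call Lemma~\ref{lem:important} only $O(\log^2(2p))$ times, always with $d=O(p)$. Their separation steps have $a=O(p)$, $b=2^{O(p)}$, and universes of size $2^{O(p)}\ell$. All their remaining work consists of graph searches and flow computations with flow value $O(p)$, and takes time $2^{O(p)}\ell$.

\begin{proof}[Proof (of Lemma~\ref{lem:compression})]
Run the procedures of Lemmas~\ref{lem:labels} and~\ref{lem:solve} one after the other. We abort any run that exceeds the bounds proved for correct runs, and we verify every output. With the first part of Lemma~\ref{lem:separation}, some correct run is described by
\[
O\bigl(p+\log^2(2p)\cdot\log\log(2^p\ell)\bigr)=O(p+\log\ell)
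\]
bits; here we use $\log^2(2p)\log\log\ell\le\log^4(2p)+(\log\log\ell)^2$. Trying all bit strings of this length gives the deterministic algorithm.

For the randomized algorithm, guess bits uniformly and use the randomized parts of Lemmas~\ref{lem:separation} and~\ref{lem:important}. A run then takes time $2^{O(p)}\ell\log^{O(1)}\ell$ and is correct with probability $2^{-O(p)}$. We repeat it $2^{O(p)}\log\ell$ times.
\end{proof}

\section{Reduction to two labels}\label{sec:labels}

In this section we prove Lemma~\ref{lem:labels}. We begin with a standard property of furthest minimum cuts.

\subsection{Hulls}

Let $A\subseteq U\subseteq V$. For $H\subseteq U$, let $\partial H=((A\cup N(H))\cap U)\setminus H$. The function $|\partial H|=|(A\cup N[H])\cap U|-|H|$ is submodular. Given disjoint sets $Y,M\subseteq U$, call $H$ \emph{admissible} if $Y\subseteq H\subseteq U\setminus M$. Among the admissible sets minimizing $|\partial H|$ there is a unique maximal one, the \emph{hull} of $(Y,M)$. By Menger's theorem, the minimum equals the maximum number of disjoint paths from $\partial Y$ to $M$ in $G[U\setminus Y]$. The hull can be computed by a maximum flow.

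\begin{lemma}\label{lem:hull}
Let $H$ be the hull of $(Y,M)$ and let $z\in U$.
\begin{enumerate}
\item The hull $H'$ of $(Y\cup\{z\},M\setminus\{z\})$ contains $H$. If $z\in M$, then $|\partial H'|\ge|\partial H|-1$. If $z\notin M$, then $|\partial H'|\ge|\partial H|$, with strict inequality when $z\notin H$.
\item If $z\notin H$, then $H$ is also the hull of $(Y,M\cup\{z\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $H\cap H'$ is admissible for $(Y,M)$, submodularity gives $|\partial(H\cup H')|\le|\partial H'|$. The set $H\cup H'$ is admissible for the new pair, so $H\subseteq H'$. If $z\in M$, then $H'\setminus\{z\}$ is admissible for $(Y,M)$ and its boundary is contained in $\partial H'\cup\{z\}$. If $z\notin M$, then $H'$ is admissible for $(Y,M)$, and we use the maximality of $H$. The second statement is immediate.
\end{proof}

\subsection{Introducing the labels one at a time}

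The procedure works in stages, and stage $i$ introduces the component $R_i$. At any moment, a vertex of an already introduced component $R_j$ has \emph{label} $j$, and every other vertex of $V\setminus S$ has label $0$. Adjacent vertices outside $S$ have the same label.

We maintain a set $Q$ of \emph{revealed} vertices. For each of them we know whether it is in $S$, and if not, its label. Initially $Q=W$, and we guess $W\cap S$. A \emph{cell} is a component of $G\setminus Q$, and its \emph{legs} are the labels of its neighbors in $Q\setminus S$. Observe that
\begin{equation}\label{eq:leg}
\text{if $R_j$ has been introduced and $N[R_j]$ meets a cell, then $j$ is a leg of this cell.}
\end{equation}
Indeed, walk from the cell through $R_j$ towards $W$ and stop at the first revealed vertex.

Between stages, \emph{every cell will have at most two legs}. We stop when no vertex of $W\setminus S$ has label $0$. Then we output $S_0=Q\cap S$. The list of a vertex in a cell consists of the nonzero legs of the cell, and the list of a vertex in $Q\setminus S$ consists of its label, if that is nonzero. By \eqref{eq:leg}, this is the required output.

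At the start of stage $i$, pick $w\in W\setminus S$ with label $0$, and let $R_i$ be its component in $G\setminus S$. Put $n_i=|N(R_i)\setminus Q|$ and $q_i=|R_i\cap Q|$, both evaluated at this moment. A vertex counted in $n_i$ is adjacent to at most two earlier components $R_j$, by \eqref{eq:leg} and the invariant. As $N(R_i)\subseteq S$, this gives
\begin{equation}\label{eq:ni}
\textstyle\sum_i n_i\le3p.
\end{equation}

\begin{lemma}\label{lem:trace}
The set $R_i\cap Q$ can be determined with at most $2(n_i+q_i)$ guessed bits.
\end{lemma}
\begin{proof}
Take $U=V\setminus(Q\cap S)$, $A=\emptyset$, $Y=\{w\}$, and $M=Q\setminus(S\cup\{w\})$, and let $H$ always denote the current hull. While $\partial H$ has an unmarked vertex $z$, guess whether $z\in R_i$. If so, add $z$ to $Y$ and remove it from $M$ if it is there. Otherwise, mark $z$ and add it to $M$.

At the end, $\partial H$ avoids $R_i$. Since $R_i$ is connected, $R_i\subseteq H$, so $R_i$ avoids $M$ and $R_i\cap Q=Y\cap Q$. Moreover, $R_i$ is admissible, so $|\partial H|\le n_i$. By Lemma~\ref{lem:hull}, the hull only grows and marked vertices stay in $\partial H$. Hence there are at most $n_i$ negative answers. At most $q_i$ positive answers concern a vertex of $M$, and each lowers $|\partial H|$ by at most one. Every other positive answer raises $|\partial H|$, so there are at most $n_i+q_i$ of those.
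\end{proof}

We do not add the vertices queried in this lemma to $Q$. After relabeling $R_i$, every cell has at most three legs. Call a cell with three legs \emph{bad}. Its legs are $0$, $i$, and one older label, and by \eqref{eq:leg} no other label occurs in it. The rest of the stage eliminates the bad cells.

\subsection{Splitting a bad cell}

A \emph{$c$-path} is a path in a cell whose first vertex has a revealed neighbor with label $c$ and whose last vertex has a revealed neighbor with another label. Every $c$-path meets $S$. We use the following observation: if a path avoids $Q\cap S$ and leads from a revealed vertex with label $c$ to a revealed vertex with another label, then it contains a $c$-path. To see this, take the part between the last revealed vertex with label $c$ and the next revealed vertex.

Let $\lambda_c(C)$ be the maximum number of disjoint $c$-paths in the cell $C$, and let $\lambda(C)=\sum_c\lambda_c(C)$. Define
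\[
\Phi=\sum_{\text{cells }C}\lambda(C)+4|Q\cap S|.
\]
Cells never have more than three legs, so $\lambda(C)\le3|C\cap S|$ and $\Phi\le4p$. Relabeling $R_i$ does not decrease $\Phi$: a $0$-path becomes a $0$-path or an $i$-path, and the other paths keep their type.

Let $C$ be a bad cell and let $\cL$ be either $\{i\}$ or the set of all three legs. We \emph{split $C$ along $\cL$} as follows. For each leg $c$, let $A_c$ be the set of vertices of $C$ that have a revealed neighbor with label $c$. For $c\in\cL$, define the boundary $\partial_c$ with $U=C$ and $A=A_c$. Start with $Y_c=\emptyset$ and $M_c=\bigcup_{c'\ne c}A_{c'}$, and let $H_c$ always be the hull of $(Y_c,M_c)$. Initially $|\partial_cH_c|=\lambda_c(C)$. While there are $c\in\cL$ and $z\in\partial_cH_c$ such that $z$ is not marked for $c$, make the following \emph{query}, which costs two bits.
\begin{itemize}
\item Guess whether $z\in S$, and if not, guess its label.
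\item If $z$ has a label $c'\in\cL$, add $z$ to $Y_{c'}$.
\item If $z\in S$ or $z$ has a label other than $c$, mark $z$ for $c$ and add it to $M_c$.
\end{itemize}
At the end, reveal all the queried vertices. Note that $M_c$ never contains a vertex with label $c$, so $Y_c$ and $M_c$ stay disjoint. By Lemma~\ref{lem:hull}, the hulls grow, no $|\partial_cH_c|$ decreases, and vertices marked for $c$ stay in $\partial_cH_c$. Each query either raises $|\partial_cH_c|$ or marks a vertex. Therefore the number of queries is at most $2\sum_{c\in\cL}|\partial_cH_c|$, for the final hulls.

\begin{lemma}\label{lem:split}
Let $\Delta$ be the change of $\Phi$ caused by the split, and let $\beta$ be the sum of $\lambda(C')$ over the bad cells $C'\subseteq C$ that it leaves. Then $\Delta\ge0$. Furthermore:
\begin{enumerate}
\item If $\cL=\{i\}$, there are at most $2|N(R_i)\cap C|$ queries, and $\beta\le\Delta+3|N(R_i)\cap C|$.
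\item If $|\cL|=3$, there are at most $2(\lambda(C)+\Delta)$ queries, and $\beta\le4\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s$ be the number of newly revealed vertices of $S$, and let $\lambda'$ be the sum of $\lambda$ over the new cells inside $C$. Thus $\Delta=\lambda'-\lambda(C)+4s$. For each leg $c$, fix $\lambda_c(C)$ disjoint $c$-paths from before the split, and call these the \emph{old paths}. An old $c$-path that avoids the $s$ new vertices contains a new $c$-path. Hence $\lambda'\ge\lambda(C)-3s$, and $\Delta\ge s\ge0$.

Let $T=\bigcap_{c\in\cL}H_c$ and $\tau=|N(T)\cap C|$. A new cell in $C$ with a leg $c\in\cL$ contains a vertex of $A_c\cup N(Y_c)$ and avoids $\partial_cH_c$, so it lies in $H_c$. Therefore the new bad cells lie in $T$. Every old path has an end in $M_i$, hence outside $T$. So an old path that meets $T$ also meets $N(T)\cap C$. It follows that at least $\lambda(C)-3\tau-3s$ old paths contain new paths in cells that are not bad, and
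\begin{equation}\label{eq:beta}
\beta\le\lambda'-\lambda(C)+3\tau+3s\le\Delta+3\tau.
\end{equation}

If $\cL=\{i\}$, then $R_i\cap C$ is admissible. Hence $\tau\le|\partial_iH_i|\le|N(R_i)\cap C|$, which proves the first statement.

Suppose that $|\cL|=3$. For each $c$, there are $|\partial_cH_c|$ disjoint paths from $\partial_cY_c$ to $M_c$. Cut each of them at its vertex in $\partial_cH_c$. It then starts next to a revealed vertex with label $c$ and ends in a vertex marked for $c$. Unless it contains one of the $s$ new vertices, it contains a new $c$-path. Thus
\begin{equation}\label{eq:hulls}
\textstyle\sum_c|\partial_cH_c|\le\lambda'+3s=\lambda(C)+\Delta-s,
\end{equation}
which bounds the number of queries. By \eqref{eq:beta}, it remains to prove $\tau\le\Delta$.

Let $\overline H_c=H_c\cup\partial_cH_c$ and $H'_c=H_c\setminus\bigcup_{c'\ne c}\overline H_{c'}$. This set is admissible for the initial pair, so $|\partial_cH'_c|\ge\lambda_c(C)$. A vertex of $\partial_cH'_c$ is in $A_c$ or has a neighbor in $H'_c$. In both cases it is in $\overline H_c$ and in no $H_{c'}$ with $c'\ne c$.

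Suppose that a vertex $z$ is in $h$ of the sets $H_c$, in $b$ of the sets $\partial_cH_c$, and in $b'$ of the sets $\partial_cH'_c$. If $h=0$, then $b'\le b$. If $h\ge2$, then $b'=0$. If $h=1$, then $b'\le1$, and $b'=1$ forces $z\in H_c\setminus H'_c$ for some $c$ and hence $b\ge1$. So $b'\le b$ always holds. Now let $z\in N(T)\cap C$. Then $h+b=3$ and $b\ge1$, so $z$ was queried. If $z\notin S$, then $z$ is in the hull of its own label. In this case $(h,b)$ is $(1,2)$ or $(2,1)$, and $b'<b$. Summing over all $z$ and using \eqref{eq:hulls}, we get
\[
\tau-s\le\textstyle\sum_c|\partial_cH_c|-\sum_c|\partial_cH'_c|\le\Delta-s.\qedhere
\]
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:labels})]
In stage $i$, apply Lemma~\ref{lem:trace} and split each of the resulting bad cells along $\{i\}$. Then, as long as there is a bad cell, split it along all three legs. Every split reveals a vertex, so the stage ends with the invariant restored.

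The values $\Delta$ of all splits in all stages add up to at most $4p$. By \eqref{eq:ni}, the splits of the first kind make at most $6p$ queries in total. Each cell split in the second way was left by an earlier split of the same stage. By Lemma~\ref{lem:split}, the values $\lambda(C)$ of these cells therefore add up to at most $4\cdot4p+3\cdot3p$. So the second kind also makes $O(p)$ queries. Consequently $|Q|=O(p)$ and $\sum_iq_i=O(p)$, and the applications of Lemma~\ref{lem:trace} cost $O(p)$ as well.
\end{proof}

\section{Locating the solution on a system of paths}\label{sec:locate}

In this section we prove Lemma~\ref{lem:locate}. Let $F$, $t$, and $\cP$ be as in that lemma, let $\epsilon=2^{-10}$, and orient each path of $\cP$ arbitrarily. A \emph{dark interval} of a path is a maximal subpath contained in $D$. A path with $j$ vertices of $S$ has at most $j+1$ dark intervals. By (P1) and (P2), the paths of $\cP$ have at most $28t$ dark intervals in total.

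\subsection{Pieces and probes}

The procedure goes through the \emph{levels} $d=d_0,d_0/2,\dots,1$, where $d_0$ is the smallest power of two with $d_0\ge25t$. It starts with $V_{d_0}=V\setminus F$, and at level $d$ it computes a set $V_{d/2}\subseteq V_d$. For $K\subseteq V_d$, let $e(K)$ be the number of paths of $\cP$ that meet $K$, and put
\[
N_d(K)=N(K)\cap V_d,\qquad f_d(K)=|N_d(K)|+e(K).
\]

A \emph{piece} of level $d$ is a component $P$ of $G[D\cap V_d]$. It satisfies $N_d(P)\subseteq S\setminus F$. In particular, pieces of level $d_0$ have $f_{d_0}(P)\le25t\le d_0$. A \emph{segment} is a maximal subpath, inside $V_d$, of a path of $\cP$. A \emph{probe} is a segment or an end vertex of a segment. A piece is \emph{visible} if some probe meets it and meets no other piece of the same level. The procedure knows the probes, but not the pieces.

Probes let us select a few unknown sets while making sure that everything else we select is harmless.

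\begin{lemma}[selection]\label{lem:select}
Suppose that $O(t)$ probes of level $d$ meet $D$. We are given $m\ge1$ and a list $\cK$ of connected subsets of $V_d$, such that each vertex is in at most $4^d$ of them. Let $P_1,\dots,P_m$ be visible pieces, and let $P_j\subseteq K_j\in\cK$. With two separation steps of total cost $O(md+m\log(2+t/m))$, we can find a set
\[
Z=K_1\cup\dots\cup K_m\cup Z'\qquad\text{with }Z'\subseteq R\cap V_d.
\]
\end{lemma}
\begin{proof}
For each $j$, fix a probe that meets $P_j$ and no other piece. Select a set of probes that contains these and no other probe meeting $D$. Next, select a subfamily of $\cK$ that contains $K_1,\dots,K_m$ and no other member meeting $S$; there are at most $4^dt$ members to avoid. Let $Z$ be the union of the selected members that meet a selected probe.

Every $K_j$ contributes to $Z$. Any other contributing member is connected and avoids $S$, so it lies in $R$ or in a piece. In the latter case its probe meets $D$ and is therefore one of the fixed probes. Then the member lies in some $P_j\subseteq K_j$.
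\end{proof}

\subsection{Containers}\label{sec:containers}

At level $d$, the analysis chooses a sequence $P_1,\dots,P_{m_d}$ of visible pieces, which cannot be extended, such that for every $j$
\[
f_d(P_j)\le d\qquad\text{and}\qquad\bigl|N_d(P_j)\setminus(N_d(P_1)\cup\dots\cup N_d(P_{j-1}))\bigr|\ge\epsilon d.
\]
We call these the \emph{chosen} pieces. The procedure guesses $m_d$.

Let $G_d$ be obtained from $G[V_d]$ by adding, for each path of $\cP$, a new vertex adjacent to the vertices of that path in $V_d$. In $G_d$, a set $K\subseteq V_d$ has exactly $f_d(K)$ neighbors. Hence each $P_j$ is contained in an important set $K_j$ of $(G_d,V_d)$ with $f_d(K_j)\le d$. We call $K_j$ the \emph{container} of $P_j$. Apply Lemma~\ref{lem:select} to the list of important sets of order at most $d$, and let $Z_d$ be the result. If $m_d=0$, let $Z_d=\emptyset$. Put
\[
L_d=N_d(Z_d),\qquad V_{d/2}=V_d\setminus(Z_d\cup L_d).
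\]

Let $L=\bigcup_dL_d$ and $\omega=\sum_dm_dd$. Let $X$ be the union of the sets $N_d(P_j)$ over all levels and all chosen pieces. The set $N_d(P_j)$ is contained in $Z_d\cup L_d$, so no vertex contributes to $X$ at two levels. Since $R$ has no neighbor in $D$, every vertex of $L_d\cap D$ lies in $N_d(K_j)$ for some container $K_j$. Therefore
\begin{equation}\label{eq:omega}
|L\cap D|\le\omega\le|X|/\epsilon\le t/\epsilon.
\end{equation}

Call a pair $(\pi,v)$ an \emph{entry} if $\pi\in\cP$ and $v$ is the first vertex of a dark interval of $\pi$ or follows a vertex of $L\cap D$ on $\pi$. There are at most $28t+4\omega$ entries. A neighbor of $V_d$ is never in the set $Z_{d'}$ of an earlier level, so $N(V_d)\subseteq F\cup L$. Consequently, if $v\in D\cap V_d$ lies on $\pi$ and is not preceded on $\pi$ by a vertex of $D\cap V_d$, then $(\pi,v)$ is an entry. This applies to the first vertex of a segment in $D$, and to the first vertex of a path in a piece.

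In particular, at most $3(28+4/\epsilon)t$ probes of level $d$ meet $D$. This argument uses only the levels before $d$, so by induction the hypothesis of Lemma~\ref{lem:select} holds at every level.

The function $x\log(2+t/x)$ is increasing, and $m_d\le t/(\epsilon d)$. So the cost of all the selections is
\begin{equation}\label{eq:cost}
O\Bigl(\omega+\sum_d\frac{t}{\epsilon d}\log(2+\epsilon d)\Bigr)=O(t).
\end{equation}
Guessing the numbers $m_d$ costs $O(\log^2(2t))=O(t)$.

\subsection{A constant fraction of the solution is reached}

Let $S^*\subseteq S\setminus F$ consist of the vertices of $X$, the vertices of $L\cap S$, and the vertices of $S$ that lie on a path of $\cP$ avoiding $D$.

\begin{lemma}\label{lem:fraction}
$|S^*|\ge\epsilon t/11$.
\end{lemma}
\begin{proof}
Consider the paths with one or two vertices of $S$; by (P3) there are at least $t$. At most $4|S^*|$ of them meet $S^*$. For a container $K$ of level $d$, at most $e(K)+4|N_d(K)|\le4d$ paths meet $K\cup N_d(K)$. This accounts for at most $4\omega$ further paths. Call the remaining ones \emph{untouched}.

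An untouched path $\pi$ meets $D$. All its vertices in $S\cup D$ survive in $V_{1/2}$, because a removed vertex of $S\cup D$ is in a container, in the neighborhood $N_d(K)$ of a container, or in $L\cap S$. If an end of $\pi$ is in $D$, let $J_\pi$ be the dark interval at that end. Otherwise $\pi$ has exactly one dark interval, since two would require three vertices of $S$; let $J_\pi$ be this interval. In both cases $J_\pi$ has a neighbor $x_\pi\in S$ on $\pi$. Let $P_\pi^d$ be the piece of level $d$ that contains $J_\pi$. It is visible: use the end vertex in the first case and the segment containing $J_\pi$ in the second.

Let $d$ be the first (that is, largest) level with $f_{d/2}(P_\pi^{d/2})>d/2$. Such a level exists, because this holds for $d=1$. Call $P'=P_\pi^{d/2}$ the \emph{final piece} of $\pi$. By the choice of $d$, we have $f_d(P_\pi^d)\le d$. The sequence chosen at level $d$ cannot be extended, so fewer than $\epsilon d$ vertices of $N_d(P_\pi^d)$ survive in $V_{d/2}$. Hence
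\[
|N_{d/2}(P')|<\epsilon d\qquad\text{and}\qquad e(P')>d/2-\epsilon d>d/4.
\]

Two final pieces are either disjoint, or equal and of the same level. Indeed, suppose that the final pieces of $\pi$ and $\pi'$ intersect and have levels $d/2\le d'/2$. Then the former is contained in the latter, so the latter is $P_\pi^{d'/2}$, and the choice of $d$ gives $d=d'$.

Since $x_\pi\in N_{d/2}(P')$, the piece $P'$ is final for fewer than $4\epsilon d<16\epsilon\,e(P')$ paths. Each incidence between a path of $\cP$ and a final piece gives a different entry. So the values $e(P')$ add up to at most $28t+4\omega$. Altogether,
\[
t\le4|S^*|+4\omega+16\epsilon(28t+4\omega)\le4|S^*|+5\omega+t/2.
\]
By \eqref{eq:omega}, $\omega\le|S^*|/\epsilon$, and the lemma follows.
\end{proof}

\subsection{Recovering the boundaries of the pieces}

The vertices of $X$ may lie inside containers. To find them, we restore a small number of the discarded vertices, so that the chosen pieces themselves become important.

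\begin{lemma}\label{lem:witness}
Let $U\subseteq V\setminus W$ and $X'\subseteq S\cap U$. There is a set $B\subseteq R\cap N(U)$ with $|B|\le2|X'|$ such that every $K\subseteq U$ meeting $X'$ satisfies
\[
g(K):=|N(K)\cap R\cap(U\cup B)|-|K\cap X'|\ge1.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:closest}, the inequalities hold for $B=R\cap N(U)$. Take a minimal subset $B$ for which they hold. Call $K\subseteq U$ \emph{tight} if it meets $X'$ and $g(K)=1$. By minimality, every vertex of $B$ is adjacent to a tight set, and hence to a maximal one. As $g$ is submodular, the union of two tight sets with a common vertex of $X'$ is tight. So the maximal tight sets have disjoint intersections with $X'$. Each of them has at most $|K\cap X'|+1\le2|K\cap X'|$ neighbors in $B$.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:locate})]
Run the procedure of Section~\ref{sec:containers}. By Lemma~\ref{lem:fraction}, it is enough to cover each of the three parts of $S^*$ by a set that avoids $D$. The union of the three sets will be $F'$.

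Select a subcollection of $\cP$ that contains the at most $4t$ paths meeting $S$ but not $D$, and none of the at most $24t$ paths meeting $D$. Take the union of these paths. Next, select a subset of $L$ that contains $L\cap S$ and avoids $L\cap D$. By \eqref{eq:omega}, both steps cost $O(t)$.

It remains to cover $X$. For each chosen piece $P$ of level $d$, let $B_P$ be given by Lemma~\ref{lem:witness} for $U=V_d$ and $X'=N_d(P)$. These sets lie in $R\cap(F\cup L)$ and have total size at most $2\omega$. The set $F\cup L$ has at most $p+\omega$ vertices in $S\cup D$. Thus a separation step of cost $O(t\log(4p/t))$ gives a set $B\subseteq R$ that contains every $B_P$.

Consider the graph $G'_d=G[V_d\cup B]$. Since $B\subseteq R$, the neighborhood of a chosen piece $P$ of level $d$ in $G'_d$ is $X'=N_d(P)$. A connected set $K$ with $P\subsetneq K\subseteq V_d$ meets $X'$. Its neighbors in $G'_d$ include $X'\setminus K$ and more than $|K\cap X'|$ vertices of $R$. So $P$ is important in $(G'_d,V_d)$, and its order is at most $d$.

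For each level with $m_d\ge1$, apply Lemma~\ref{lem:select} to the important sets of $(G'_d,V_d)$ of order at most $d$, this time with $K_j=P_j$. The resulting set $Z$ is the union of the chosen pieces of level $d$ and a subset of $R$. Hence $N_d(Z)$ contains every $N_d(P_j)$ and avoids $D$. These sets $N_d(Z)$ cover $X$, and their total cost is again bounded by \eqref{eq:cost}. There are $O(\log(2t))$ levels and at most four separation steps per level.
\end{proof}

\section{Finding a solution by flows in a 2CNF formula}\label{sec:flow}

We now prove Lemma~\ref{lem:solve}. Let $G_0=G\setminus S_0$, and guess $p_0=|S\setminus S_0|$. We may assume that every list has exactly two elements, by padding it with unused indices $c$ and setting $R_c=\emptyset$ for these.

\subsection{The formula}

We maintain a set $F$ of \emph{tied} vertices with $W\cup S_0\subseteq F\subseteq R\cup S$. Initially $F=W\cup S_0$. We write $t=|S\setminus F|$.

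For $v\in V(G_0)$ and $c\in\Lambda(v)$, introduce variables $x_{v,c}$ and $y_{v,c}$. If $c\notin\Lambda(v)$, both symbols denote the constant false. In the \emph{intended assignment}, for $c\in\Lambda(v)$, the variable $x_{v,c}$ is true if and only if $v\in R_c$, and $y_{v,c}$ is true if and only if $v\in R_c\cup S$. The formula $\phi$ has the following \emph{hard} clauses:
\begin{itemize}
\item $(x_{w,c})$ for every $w\in W\cap R_c$;
\item $(x_{u,c}\to y_{v,c})$ for every ordered pair of adjacent vertices $u,v$ of $G_0$ and every $c\in\Lambda(u)$;
\item $(\overline x_{u,c}\vee\overline x_{v,c})$ for every pair $(u,v)\in\T$ in $G_0$ and every $c\in\Lambda(u)\cap\Lambda(v)$;
\item some unit clauses, added during the procedure, that are true in the intended assignment.
\end{itemize}
Each vertex $v$ of $G_0$ also has the two \emph{soft} clauses $(y_{v,c}\to x_{v,c})$, for $c\in\Lambda(v)$.

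If $v\in F\setminus S_0$ and $\Lambda(v)=\{a,b\}$, then we substitute $\overline x_{v,b}$ for $y_{v,a}$ and $\overline x_{v,a}$ for $y_{v,b}$ everywhere. Both soft clauses of $v$ become $(x_{v,a}\vee x_{v,b})$, and we keep only one copy. The substitution agrees with the intended assignment, because $v\in R_a\cup R_b\cup S$.

By Lemma~\ref{lem:labels}, the intended assignment satisfies the hard clauses. It violates exactly the soft clauses of the vertices in $S\setminus S_0$, and there are $p_0+t$ of these.

\begin{lemma}\label{lem:sound}
If an assignment satisfies the hard clauses, then $S_0$ together with the vertices that have a violated soft clause is a multicut.
\end{lemma}
\begin{proof}
Suppose that a path joining a pair $(u,v)\in\T$ avoids this set. It contains a vertex $w\in W\setminus S_0$, say $w\in R_c$, and $x_{w,c}$ is true. The edge clauses and the soft clauses make $x_{z,c}$ true for every vertex $z$ of the path. This violates the clause of the pair.
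\end{proof}

The \emph{network} of $\phi$ has a node for every literal, a source $\top$, and a sink $\bot=\overline\top$. A unit clause $(\alpha)$ is read as $(\alpha\vee\bot)$. A clause $(\alpha\vee\beta)$ gives the arcs $\overline\alpha\to\beta$ and $\overline\beta\to\alpha$. Their capacity is $1$ if the clause is soft and infinite if it is hard. Let $\mu$ be the value of a maximum flow. If an assignment satisfies the hard clauses and violates $s$ soft clauses, then its true literals, together with $\top$, form a cut of capacity $2s$. In particular,
\[
\mu\le2(p_0+t)\le4p.
\]
The next lemma is a form of the known flow-based branching for \textsc{Almost 2SAT} \cite{IOY,RS}.

\begin{lemma}\label{lem:branch}
In time $O(p\ell)$, we can find either an assignment that satisfies the hard clauses and violates $\mu/2$ soft clauses, or a variable $z$ such that adding either one of the hard clauses $(z)$ and $(\overline z)$ increases $\mu$.
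\end{lemma}
\begin{proof}
The \emph{mirror} of an arc $\alpha\to\beta$ is $\overline\beta\to\overline\alpha$. Average a maximum flow with its mirror image. The residual graph of the resulting maximum flow is closed under mirroring, and it stays so after adding the arc $\bot\to\top$. It is therefore the implication graph of a 2CNF formula in which $\top$ is treated as a variable. By \cite{APT}, we can find in linear time either an assignment with no arc from a true literal to a false one, or a variable $z$ such that $z$ and $\overline z$ are reachable from each other.

In the first case, $\top$ is true because of the added arc. The true literals then form a minimum cut, as required. In the second case, $z\ne\top$, as there is no augmenting path. The clause $(z)$ adds the arcs $\top\to z$ and $\overline z\to\bot$. Follow the walk from $\top$ through $z$ and $\overline z$ until it first reaches $\bot$. This walk does not use the arc $\bot\to\top$, so the flow can be augmented along it. The clause $(\overline z)$ is symmetric.
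\end{proof}

\subsection{From a large flow to a system of paths}

Suppose that $\mu>2p_0$, which implies $t\ge1$. Decompose an integral maximum flow into $\mu$ simple \emph{flow paths}. A flow path \emph{visits} $v$ whenever it uses an arc of a soft clause of $v$. In total, a vertex outside $F$ is visited at most four times, and a vertex of $F$ at most twice. Every flow path visits $S$, since it leaves the cut of the intended assignment.

Let $\cF$ be the set of flow paths that visit $S\setminus F$. At most $2(p_0-t)$ flow paths visit $S\cap F$, so
\begin{equation}\label{eq:F}
2t<|\cF|\le4t.
\end{equation}
There are at most $2(p_0+t)$ visits to $S$, and the flow paths outside $\cF$ make at least $\mu-|\cF|>2p_0-4t$ of them. Hence the paths of $\cF$ make at most $6t$ visits to $S$.

A visit to $v\notin F$ is \emph{positive} if it uses an arc $y_{v,c}\to x_{v,c}$, and \emph{negative} if it uses an arc $\overline x_{v,c}\to\overline y_{v,c}$. For such a $v$, the arcs entering $y_{v,c}$ come from $\top$ or from $x_{u,c}$ for a neighbor $u$ of $v$. For any $u$, tied or not, the arcs entering $x_{u,c}$ are a soft arc of $u$ and possibly arcs from $\top$. So a positive visit to $v$ is either the first visit of its flow path, or it comes directly after a visit to a neighbor $u$ of $v$ that ends in $x_{u,c}$. Symmetrically, a negative visit to $v$ is either the last visit of its flow path, or it comes directly before a visit to a neighbor $u$ that starts in $\overline x_{u,c}$.

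A \emph{run} is a maximal block of consecutive visits of a flow path that are all outside $F$ and all of the same sign. By the above, the visits of a run use the same index $c$, and its vertices form a path in $G\setminus F$.

\begin{lemma}\label{lem:runs}
The runs of the flow paths in $\cF$ satisfy (P1)--(P3).
\end{lemma}
\begin{proof}
Property (P1) holds because a vertex is visited at most four times. In particular, the runs contain at most $4t$ visits to $S$.

For (P2), note that a run that meets $D$ but not $S$ lies in $D$. A positive run inside $D$ either starts its flow path or comes directly after a visit to a vertex $u\in F$ adjacent to it. In the latter case $u\in S$, since $F\subseteq R\cup S$. So there are at most $4t+6t$ positive runs inside $D$, and by symmetry at most $10t$ negative ones. Together with the at most $4t$ runs that meet $S$, this gives at most $24t$.

For (P3), let $r$ runs meet $S$, and let $r_3$ of them do so at least three times. Then $r>2t$ by \eqref{eq:F}, and $r+2r_3\le4t$. Hence $r_3<t$ and $r-r_3>t$.
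\end{proof}

\subsection{The procedure}

\begin{proof}[Proof (of Lemma~\ref{lem:solve})]
Repeat the following steps.
\begin{enumerate}
\item If $\mu\le2p_0$, apply Lemma~\ref{lem:branch}. If it returns an assignment, output the multicut of Lemma~\ref{lem:sound} and stop. Its size is at most $|S_0|+p_0\le p$. If it returns a variable, guess the intended value of this variable and add the corresponding unit clause.
\item If $\mu>2p_0$, perform a \emph{round}. Compute the flow paths, and guess $t$ and $\cF$. Apply Lemma~\ref{lem:locate} to the runs of $\cF$ to obtain a set $F'$. Add to $F$ those vertices of $F'$ that are not visited by any flow path outside $\cF$.
\end{enumerate}

A round preserves $F\subseteq R\cup S$. The flow paths outside $\cF$ do not visit $S\setminus F$, so at least $\delta t$ vertices of $S$ become tied. If $t_j$ is the value of $t$ in round $j=0,1,\dots$, then $1\le t_j\le(1-\delta)^jp$. Thus there are $O(\log(2p))$ rounds, and $O(\log^2(2p))$ separation steps.

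The set $\cF$ consists of at most $4t$ of at most $4p$ flow paths. Hence guessing $t$ and $\cF$ costs $O(t\log(4p/t))$, which is also the cost of Lemma~\ref{lem:locate}. The function $x\log(4p/x)$ is increasing on $(0,p]$, so
\[
\sum_jt_j\log(4p/t_j)\le\sum_{j\ge0}(1-\delta)^jp\Bigl(2+j\log\frac1{1-\delta}\Bigr)=O(p).
\]

It remains to count the guesses in step~1. Tying a vertex identifies some nodes of the network and removes two soft arcs of that vertex. The flow paths outside $\cF$ use no soft arc of a newly tied vertex, so they still form a flow after the round. By \eqref{eq:F}, round $j$ therefore lowers $\mu$ by at most $4t_j$. Every guess in step~1 raises $\mu$ by at least one, and $\mu\le4p$ throughout. So there are at most $4p+4\sum_jt_j=O(p)$ such guesses. In particular, the procedure terminates, and it can only do so by finding a multicut.
\end{proof}

\appendix
\section{Separation steps and important sets}\label{app}

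Naor, Schulman, and Srinivasan \cite{NSS} give the following two constructions.
\begin{itemize}
\item A family of $r^{O(1)}\log u$ functions $[u]\to[r^2]$ such that every set of at most $r$ elements is mapped injectively by one of them. It is computable in time $(ru)^{O(1)}$.
\item A family of $2^{O(r)}\log u$ subsets of $[u]$ that realizes every possible intersection with every set of at most $r$ elements. It is computable in time $2^{O(r)}u^{O(1)}$.
\end{itemize}
The first part of Lemma~\ref{lem:separation} is a statement about cover-free families, for which sharper results are known \cite{BG}. We include a short derivation.

\begin{proof}[Proof (of Lemma~\ref{lem:separation})]
For the first part, we may assume $b\ge a$. Let $r=a+b$. Guess a function of the first family that is injective on $A\cup B$; this reduces the universe to $[r^2]$. Take a 2-universal family of $r^{O(1)}$ hash functions from $[r^2]$ to $[b]$. The expected number of colliding pairs in $A\times B$ is at most $a$. So some member $h$ maps at most $a$ elements of $B$ into $h(A)$. Guess $h$ and $h(A)$. Then guess a set from the second family that contains $A$ and avoids these at most $a$ elements, and intersect it with $h^{-1}(h(A))$. In total we use
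\[
O(\log r+\log\log u)+a\log(eb/a)+O(a)=O(\kappa+\log\log u)
\]
bits. For the second part, the success probability is at least
\[
\Bigl(\frac a{a+b}\Bigr)^a\Bigl(\frac b{a+b}\Bigr)^b\ge\Bigl(\frac a{e(a+b)}\Bigr)^a=2^{-O(\kappa)}.\qedhere
\]
\end{proof}

A $v$--$r$ separator is a set of vertices, other than $v$ and $r$, whose deletion disconnects $v$ from $r$. It is \emph{important} \cite{Marx06} if it is inclusionwise minimal and no separator of at most the same size leaves a strictly larger component containing $v$. We use two known results.
\begin{itemize}
\item There are at most $4^d$ important $v$--$r$ separators of size at most $d$, and they can be listed in time $4^d$ times a polynomial \cite{CLL,MR14}.
\item Given a connected graph with $m$ edges and a vertex $r$, a randomized algorithm lists, with high probability, the important $v$--$r$ separators of size at most $d$ for all $v\ne r$ in total time $2^{O(d)}m\log^{O(1)}m$ \cite[Theorem~1.3]{ALLS}.
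\end{itemize}

\begin{proof}[Proof (of Lemma~\ref{lem:important})]
Add a vertex $r$ adjacent to every vertex of $V(G')\setminus U$. A component that does not contain $r$ is itself important, and it has no other important subset; we handle such components directly. After deleting any $v$--$r$ separator, the component of $v\in U$ is a connected subset of $U$. Conversely, $N_{G'}(K)$ is a $v$--$r$ separator for every connected $K$ with $v\in K\subseteq U$. Comparing the definitions, $K\ni v$ is important if and only if it is the component of $v$ for an important $v$--$r$ separator. This gives the bound $4^d$ and the deterministic algorithm.

For the randomized algorithm, use \cite{ALLS} and group the vertices by the separators listed for them. If a separator is listed for $v$, then it is listed for the whole component of $v$. So the important sets are the connected components of the groups. Each vertex is in at most $4^d$ groups, so these components can be found within the time bound.
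\end{proof}

\end{document}
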